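\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\T}{\mathcal T}
\newcommand{\tA}{\widetilde A}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{Theorem}{THEOREM}
\newtheorem{Proposition}{PROPOSITION}
\newtheorem{Lemma}{LEMMA}
\newtheorem{Corollary}{COROLLARY}

\title{Cohomology of the Poisson Bracket on $\R^{2n}$\\ and of Its Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lie algebra cohomology of the Moyal bracket is computed in all degrees, by
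showing that the Loday--Quillen--Tsygan theorem holds without passing to
matrices exactly for the algebras with no finite-dimensional representations.
The Gelfand--Fuks cohomology of Hamiltonian and of divergence-free vector fields
is shown to be infinite-dimensional, and its order of growth is found.
\end{abstract}

Two deformation problems are posed in \cite{BFFLS}: to deform the product of
functions, and to deform the Poisson bracket as a Lie bracket. The first is
governed by Hochschild cohomology. Tamarkin classified its solutions on the plane
\cite{T}, and Kontsevich on any manifold \cite{K}. The second is governed by Lie
algebra cohomology, which has been computed in degrees up to three \cite{V,Gu}
and in small weights. Here we study this cohomology in all degrees, both after
quantization and before it.

After quantization the polynomials on $\R^{2n}$ form the Weyl algebra. Feigin and
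Tsygan found the cohomology of the Lie algebra of infinite matrices over it
\cite{FT}. Feigin conjectured, for $n=1$, that the Weyl algebra itself has the
same cohomology \cite{Fe}, and Shoikhet wrote down cocycles \cite{Sh1}. We prove
the conjecture for every $n$, and with coefficients in any bimodule. It is a case
of Theorem 1, which applies to arbitrary associative algebras.

Before quantization one meets the Lie algebra of Hamiltonian vector fields.
Gelfand, Kalinin and Fuks discovered an exotic class in its cohomology in 1972
\cite{GKF}. Perchik gave a formula for the Euler characteristics \cite{P}, and a
few more classes have been found by computer, see \cite{KM}. To my knowledge it
has remained open whether this cohomology is finite-dimensional, see
\cite{Fu,MSS}. Theorem 2 shows that it is not: in weights up to $w$ the logarithm
of its dimension has the exact order $w^{2n/(2n+1)}$.

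\medskip

Let $k$ be a field of characteristic zero, $A$ an associative $k$-algebra with
unit, and $\fa$ the space $A$ with the commutator bracket. A
\emph{representation of dimension $N\ge1$} is a unital homomorphism
$A\to M_N(K)$, where $K$ is any field containing $k$. Complexes are graded
homologically, $[1]$ raises degrees by one, and the Koszul sign rule is used.
Let $CC(A)$ be the cyclic complex of Connes, and put
$$
L(A)=\Sym\bigl(CC(A)[1]\bigr)=\bigoplus_{r\ge0}\bigl(k[S_r]\otimes A[1]^{\otimes r}\bigr)_{S_r}.
$$
Here $S_r$ acts on $k[S_r]$ by conjugation, and the second equality is the
decomposition of a permutation into cycles. The homology of $L(A)$ is
$\Sym(HC(A)[1])$. By \cite{LQ,Ts} it is the homology of $\gl_\infty(A)$. The
inclusion $\fa=\gl_1(A)\subset\gl_\infty(A)$ corresponds to the following map on
the Chevalley--Eilenberg complex $C(\fa)=\Sym(A[1])$:
$$
\iota:C(\fa)\to L(A),\qquad
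a_1\cdots a_r\mapsto\sum_{\sigma\in S_r}\sigma\otimes a_1\otimes\cdots\otimes a_r .
$$

\begin{Theorem}
1) Let $q\ge1$. If $A$ has no representation of dimension at most $(2q^2+1)^2$,
then $\iota$ is an isomorphism on $H_p$ for all $p\le q$.

2) If $A$ has a representation of dimension $N$, then $\iota$ is not surjective
on $H_{2N+1}$.

Thus $\iota$ induces an isomorphism $H_*(\fa)\cong\Sym(HC_*(A)[1])$ if and only
if $A$ has no finite-dimensional representations.
\end{Theorem}

{\bf Remark 1.} The difference between $C(\fa)$ and $L(A)$ comes from the trace
identities of $1\times1$ matrices. We resolve these identities and show that, in
each degree, the correction depends only on a quotient of $A$ satisfying a
polynomial identity. Determinantal resolutions are used to compare stable and
unstable invariant theory in \cite{SSW}. The organization of the corrections was
suggested by the `giant graviton' expansion of matrix integrals \cite{Mu,Le}.
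For Lie derivations, that is, in degree one, the role of polynomial identities
is familiar from the theory of functional identities \cite{BCM}.

\medskip

The proof takes four lemmas. We begin with a construction that includes both
$C(\fa)$ and $L(A)$.

A \emph{system} $X$ assigns a vector space $X(I,J)$ to each pair of finite sets,
functorially in bijections, together with natural maps
$$
\partial_{ij}:X(I,J)\to X(I\setminus i,J\setminus j),\qquad i\in I,\ j\in J.
$$
We require that $\partial_{ij}$ and $\partial_{i'j'}$ commute when $i\ne i'$ and
$j\ne j'$. Write $X(r)$ for the value on $I=J=\{1,\dots,r\}$. For a dg algebra
$R$, possibly without unit, put
$$
\Psi(X,R)=\bigoplus_{r\ge0}\bigl(X(r)\otimes R[1]^{\otimes r}\bigr)_{S_r}.
$$
We call the factors $a_1,\dots,a_r\in R[1]$ \emph{letters}. The letter $a_i$ has
an \emph{exit} $i\in I$ and an \emph{entrance} $i\in J$.

The differential is that of $R$ plus a sum over all pairs $i\ne j$. The term
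$(i,j)$ applies $\partial_{ij}$ and replaces $a_i,a_j$ by the letter $a_ia_j$,
with the sign of the bar construction. The new letter keeps the entrance of
$a_i$ and the exit of $a_j$. In the square of the differential, any two
contractions occur in both orders, and the two terms cancel as in the bar
construction. The functor $X\mapsto\Psi(X,R)$ is exact.

Let $Z$ be any functor on pairs of finite sets and bijections. Define a system by
$$
F(Z)(I,J)=\bigoplus_E Z(I_E,J_E).
$$
Here $E$ runs over the partial matchings between $I$ and $J$, and $I_E,J_E$ are
the unmatched subsets. The map $\partial_{ij}$ deletes the edge $ij$ from $E$,
and it is zero if $ij\notin E$.

Let $Z^0$ be $k$ on $(\emptyset,\emptyset)$ and zero elsewhere. Then
$F(Z^0)(I,J)$ is spanned by the bijections $I\to J$, and $\Psi(F(Z^0),A)=L(A)$.
The sums of all bijections span a subsystem $D$. We have $\Psi(D,A)=C(\fa)$, and
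the inclusion $D\subset F(Z^0)$ gives $\iota$.

Denote by $S^\lambda$ the irreducible representation of a symmetric group with
diagram $\lambda$.

\begin{Lemma}
There is an exact sequence of systems
$$
0\to D\to F(Z^0)\xrightarrow{\delta}F(Z^1)\xrightarrow{\delta}F(Z^2)\to\cdots
$$
with the following properties.

1) For $i\ge1$, the space $Z^i(j)$ vanishes unless $s=j-i\ge1$. In that case it
is a finite sum of $S_j\times S_j$-modules $S^\lambda\boxtimes S^\mu$ with
$\lambda_{s+1}\le s$ and $\mu_{s+1}\le s$.

2) The map $\delta$ has the form
$\delta(E,z)=\sum_{E'\subset E}(E\setminus E',\varphi_{E'}z)$, where the linear
map $\varphi_{E'}$ does not depend on $E\setminus E'$.
\end{Lemma}

{\em Proof.} Let $P,Q$ be vector spaces of countable dimension. Consider the
Segre ring $\bigoplus_rS^rP\otimes S^rQ$ as a module over $\Sym(P\otimes Q)$, and
take its minimal $GL(P)\times GL(Q)$-equivariant free resolution. By Lascoux's
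theorem (\cite{La}, \cite[\S6.1]{W}), the generators of the $i$-th term are
$\bigoplus S_\lambda P\otimes S_\mu Q$, where
$$
\lambda=(s+\alpha_1,\dots,s+\alpha_s,s,\beta'_1,\beta'_2,\dots),\quad
\mu=(s+\beta_1,\dots,s+\beta_s,s,\alpha'_1,\alpha'_2,\dots).
$$
The sum is over $s\ge0$ and partitions $\alpha,\beta$ with at most $s$ parts such
that $i=s^2+|\alpha|+|\beta|$. A prime denotes the transposed partition. In
particular $|\lambda|=|\mu|=i+s$.

Take the part of the resolution which is multilinear in basis vectors $e_i\in P$,
$i\in I$, and $f_j\in Q$, $j\in J$, and dualize it. Multiplication by
$e_i\otimes f_j$ becomes $\partial_{ij}$. A free module becomes a system $F(Z)$,
and the Segre ring becomes $D$. This gives the sequence and 1). Property 2) says
that the differential of the resolution is $\Sym(P\otimes Q)$-linear.\qed

Form the total complex
$$
K(R)=\bigoplus_{i\ge0}\Psi(F(Z^i),R)[-i],
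$$
and let $K^+(R)$ be the subcomplex $i\ge1$. A partial matching joins the letters
into oriented cycles and paths. Each path has one free entrance and one free
exit. Therefore, as complexes,
\begin{equation}\label{paths}
\Psi(F(Z^i),R)=L(R)\otimes\bigoplus_j\bigl(Z^i(j)\otimes{\rm Bar}(R)^{\otimes j}\bigr)_{S_j},
\end{equation}
where ${\rm Bar}(R)=\bigoplus_{r\ge1}R[1]^{\otimes r}$ is the bar complex.

The map $\delta$ only cuts edges, so it never creates a cycle. Hence the terms of
$K^+(R)$ without cycles form a subcomplex, which we denote by $\Theta(R)$. Each
of its terms has at least $j\ge i+1$ letters. So if $R$ lies in nonnegative
degrees, then $\Theta(R)$ lies in positive degrees.

\begin{Lemma}
The functor $\Theta$ preserves quasi-isomorphisms. If $H_p(\Theta(A))=0$ for
$p\le q$, then $\iota$ is an isomorphism on $H_p$ for $p\le q$.
\end{Lemma}

{\em Proof.} Both filtrations used in this proof are increasing, exhaustive and
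bounded below.

First filter by the number of letters. On the associated graded complex only
$\delta$ and the differential of $R$ remain, and for a given number of letters
only finitely many $i$ occur. The K\"unneth formula now gives the first claim.
The exactness in Lemma 1 shows that $C(\fa)\to K(A)$ is a quasi-isomorphism.

Next filter $K^+(A)$ by the number of cycles. The terms of $\delta$ that cut an
edge of a cycle lower this number. By Lemma 1, 2), the other terms act on the
paths alone. So by (\ref{paths}) the associated graded complex is
$L(A)\otimes\Theta(A)$. Since $L(A)$ lies in nonnegative degrees,
$H_p(K^+(A))=0$ for $p\le q$. It remains to apply the long exact sequence of
$0\to K^+(A)\to K(A)\to L(A)\to0$.\qed

We compute $\Theta(A)$ from the values of $\Theta$ on the free algebras without
unit $\overline TV=\bigoplus_{r\ge1}V^{\otimes r}$.

By a \emph{right module} $M$ we mean a right module over the operad of
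associative algebras without unit \cite{Fr}. It is a sequence of $S_r$-modules
$M(r)$, $r\ge1$, whose elements behave like multilinear expressions in $r$
variables: one can substitute a product of variables for a variable. For a dg
algebra $R$, let $M\circ R$ be the quotient of
$\bigoplus_rM(r)\otimes_{S_r}R^{\otimes r}$ that identifies substitution in $M$
with multiplication in $R$. Then
\begin{equation}\label{free}
M\circ\overline TV=\bigoplus_rM(r)\otimes_{S_r}V^{\otimes r}.
\end{equation}
Let $\T(r)$ be the multilinear part of $\Theta(\overline T(x_1,\dots,x_r))$. Then
$\T$ is a complex of right modules in positive degrees, and $\Theta(R)=\T\circ R$.

Fix $q\ge1$, and put $m=2q^2$ and $\ell=(m+1)^2$. Let $\chi$ be the character of
$S_\ell$ whose diagram is the square of side $m+1$. Consider the nonzero
polynomial
$$
f=\sum_{\sigma\in S_\ell}\chi(\sigma)\,y_0\,x_{\sigma(1)}\,y_1\,x_{\sigma(2)}\cdots x_{\sigma(\ell)}\,y_\ell .
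$$
Identities of this shape are due to Amitsur and Regev \cite{AR}. We say that $f$
\emph{kills} $M$ if substituting $f$ for any variable of any element of $M$ gives
zero.

\begin{Lemma}
The polynomial $f$ kills $H_s(\T)$ for $1\le s\le q$.
\end{Lemma}

{\em Proof.} The homology of ${\rm Bar}(\overline TV)$ is $V[1]$. The complex
$\T(r)$ is finite-dimensional. Filtering it by $i$ and using (\ref{paths}), we
see that $H_s(\T(r))$ is a subquotient of $Z^{r-s}(r)\otimes{\rm sgn}$, where
$S_r$ acts diagonally.

We use the hook theorem of \cite{BR}: for a superspace of dimension $a|a$, the
module $S^\lambda$ occurs in $(k^{a|a})^{\otimes r}$ if and only if
$\lambda_{a+1}\le a$. By Lemma 1, the module $Z^{r-s}(r)$ is a sum of modules
$S^\lambda\otimes S^\mu$ with both factors occurring in $(k^{q|q})^{\otimes r}$.
We have $k^{q|q}\otimes k^{q|q}=k^{m|m}$, and the twist by sgn only exchanges the
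even and odd parts. Hence $H_s(\T(r))$ embeds in a multiple of
$(k^{m|m})^{\otimes r}$ for every $r$.

By the hook theorem again, $\sum_\sigma\chi(\sigma)\sigma$, permuting any $\ell$
of the variables, acts by zero on $H_s(\T(r))$. To substitute $f$ is to
substitute the monomial $y_0x_1y_1\cdots x_\ell y_\ell$ and then apply this
operator.\qed

Choose a surjective quasi-isomorphism $\epsilon:\tA\to A$ of dg algebras without
unit, where $\tA=(\overline TV,d)$ and $V$ lies in nonnegative degrees. The
cobar-bar resolution will do.

\begin{Lemma}
Suppose that $A$ has no representation of dimension at most $\ell$, and that $f$
kills a right module $M$. Then $M\circ\tA$ is acyclic.
\end{Lemma}

{\em Proof.} For a dg algebra $R$ let $I(R)$ be the span of the values of $f$.
This is a dg ideal, because $f$ is multilinear, begins with $y_0$ and ends with
$y_\ell$. Put $B=\tA/I(\tA)$. Since $f$ kills $M$, the projection $p:\tA\to B$
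induces an isomorphism $M\circ\tA\to M\circ B$.

We first show that $H_0(B)=A/I(A)$ is zero. Otherwise this unital algebra has a
simple quotient, which satisfies the identity $f$ of degree $2\ell+1$. By
Kaplansky's theorem \cite{R}, a simple unital algebra with an identity of degree
$e$ is central simple of degree at most $e/2$ over its center. Extending scalars,
we obtain a representation of $A$ of dimension at most $\ell$, a contradiction.

Next we show that $B$ is acyclic. Choose $u\in\tA_0$ with $\epsilon(u)=1$. The
map $x\mapsto x-ux$ is a chain map of right $\tA$-modules with values in the
acyclic ideal $\ker\epsilon$. As a right module, $\tA=V\otimes(k\oplus\tA)$ is
free on $V$. By induction on the degree of $v\in V$ we can choose
$\eta(v)\in\ker\epsilon$ with
$$
d\eta(v)=v-uv-\eta(dv),
$$
and extend by $\eta(va)=\eta(v)a$. Then $x-ux=(d\eta+\eta d)x$ for all $x$. The
map $\eta$ preserves $I(\tA)$, since it acts on a value of $f$ through the first
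factor $y_0$. So multiplication by $u$ is the identity on $H_*(B)$. But $u$ is a
boundary in $B$, because $H_0(B)=0$. Thus $H_*(B)=0$.

Evaluation at $t=0$ and $t=1$ is now a surjection
$B\otimes k[t,dt]\to B\times B$ with acyclic kernel. By induction on the degree
of the generators, the homomorphism $(0,p):\tA\to B\times B$ lifts to a
homomorphism of dg algebras $\tA\to B\otimes k[t,dt]$. The lift induces a chain
map
$$
M\circ\tA\to M\circ(B\otimes k[t,dt])\to(M\circ B)\otimes k[t,dt],
$$
where the second arrow multiplies the forms. Its value at $t=0$ is zero, and its
value at $t=1$ is the isomorphism $M\circ p$. An isomorphism homotopic to zero
has acyclic source.\qed

{\em Proof of Theorem 1.} 1) By Lemma 2, the complex $\Theta(A)$ is
quasi-isomorphic to $\Theta(\tA)=\T\circ\tA$. This is a first quadrant bicomplex,
graded by the degree in $\T$ and the degree in $\tA$. By (\ref{free}), its
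homology with respect to the differential of $\T$ is
$\bigoplus_{s\ge1}H_s(\T)\circ\tA$. By Lemmas 3 and 4, the rows with $s\le q$ are
acyclic. So $H_p(\Theta(A))=0$ for $p\le q$, and Lemma 2 applies.

2) Let $\rho:A\to M_N(K)$ be a representation. Then $\tr\rho(a_0\cdots a_{2N})$ is
a cyclic cocycle with values in $K$. Extend it to $L(A)$ by zero on all the other
summands. It takes the value $N\ne0$ on the cycle $1^{\otimes(2N+1)}$. Its
composition with $\iota$ is $\tr\rho(a_0\,{\rm St}_{2N}(a_1,\dots,a_{2N}))$, where
${\rm St}_{2N}$ is the standard alternating polynomial. This vanishes by the
Amitsur--Levitzki theorem \cite{R}. So the class of $1^{\otimes(2N+1)}$ is not in
the image of $\iota$.\qed

The theorem also determines the cohomology with coefficients, and so the
deformation complex of the commutator.

\begin{Corollary}
Let $A$ have no finite-dimensional representations, and let $M$ be a unital
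$A$-bimodule, on which $\fa$ acts by commutators. Then
\begin{align*}
H_q(\fa;M)&\cong\bigoplus_{i+j=q}HH_i(A,M)\otimes H_j(\fa),\\
H^q(\fa;M)&\cong\bigoplus_{i+j=q}\Hom\bigl(H_j(\fa),HH^i(A,M)\bigr).
\end{align*}
\end{Corollary}

{\em Proof.} The square-zero extension $A\oplus M$ has no finite-dimensional
representations either. Apply Theorem 1 to it, and take the part of $\iota$ which
is linear in $M$. We get a quasi-isomorphism
$$
C(\fa;M)\to C(A,M)\otimes L(A),
$$
natural in $M$, where $C(A,M)$ is the Hochschild chain complex. This proves the
first formula. For $M=A\otimes A$ both sides are complexes of free bimodules in
nonnegative degrees, so the map is a homotopy equivalence of such complexes.
Taking bimodule maps into an arbitrary $M$ gives the second formula.\qed

\begin{Corollary}
Let $\fa$ be the Lie algebra of polynomials on $\R^{2n}$ with the Moyal bracket
at $h=1$. Then $H^*(\fa)$ is an exterior algebra with one generator in each of
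the degrees $2n+1,2n+3,2n+5,\dots$, and $H^*(\fa;\fa)\cong H^*(\fa)$.
\end{Corollary}

{\em Proof.} The relation $[\partial,x]=1$ has no solution in matrices in
characteristic zero, so the Weyl algebra $A$ has no finite-dimensional
representations. Its Hochschild cohomology is $k$ in degree $0$, and its
Hochschild homology is $k$ in degree $2n$ \cite{Sr,FT}. By Connes' exact
sequence, $HC_j(A)$ is $k$ for $j=2n,2n+2,\dots$ and zero otherwise. Now apply
Theorem 1 and Corollary 1.\qed

{\bf Remark 2.} The preprint \cite{Sh2} announces two independent classes in
$H^3(\fa)$ for $n=1$, against Feigin's conjecture. Corollary 2 is incompatible
with that announcement, whose computation I have not re-examined. By the
inequality (\ref{semi}) below, a second class would force a second class in $H^3$
of the Poisson algebra. The computations in \cite{GKF,KM} give only one, in the
weights they reach.

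\medskip

{\bf Remark 3.} Theorem 1 and Corollary 1 apply to $A=C^\infty(X)((h))$ with any
differential star product on a symplectic manifold $X$ of positive dimension.
Here $k=\R((h))$, and no continuity is imposed on cochains. Indeed, the Weyl
algebra is simple, and by Kaplansky's theorem it does not satisfy ${\rm St}_{2N}$.
So in it $1=\sum a\,{\rm St}_{2N}(b_1,\dots,b_{2N})\,c$. Cover $X$ by finitely
many open sets, each a disjoint union of Darboux balls, and take a subordinate
partition of unity $\rho_j$. Over each of these sets the product is equivalent to
the Moyal product, so the same relation holds there. Multiply it by $\rho_j$, and
cut off $a,b_i,c$ away from the support of $\rho_j$. By locality, $\rho_j$ lies
in the ideal of $A$ generated by the values of ${\rm St}_{2N}$. Hence so does
$1$, and $A$ has no representation of dimension $N$.

\medskip

We now turn to the bracket before quantization. Betti numbers do not change under
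complexification, so we work over $\C$. Let $V=\C^d$, and let $\g$ be one of the
following Lie algebras with formal power series coefficients:
\begin{itemize}
\item the algebra $\fh$ of Hamiltonian vector fields on $V$, where $d=2n$;
\item the algebra $\fs$ of divergence-free vector fields on $V$, where $d\ge2$;
\item the subalgebras $\fh^0,\fs^0$ of fields vanishing at the origin;
\item the Poisson algebra $\fp$ of functions on $V$, where $d=2n$.
\end{itemize}
Put $\nu=d-1$ for $\fs,\fs^0$, and $\nu=1$ in the other cases.

We have $\g=\prod_j\g_j$, where $\g_j$ consists of the fields with coefficients
of degree $j+1$, or of the functions of degree $j+2$. The subalgebra $\g_0$ is
$\mathfrak{sp}_d$ or $\mathfrak{sl}_d$. Let $G\subset SU(d)$ be its compact form.
Cochains are continuous, as usual in Gelfand--Fuks theory. Give $\g_j^*$ the
weight $j$. Then the cochain complex is a direct sum of finite-dimensional
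complexes, one for each weight $w$. Let $\chi_w$ be the Euler characteristic of
$H^*(\g,\g_0)$ in weight $w$, and put $\chi_w^\pm=\max(\pm\chi_w,0)$.

\begin{Theorem}
Put
$$
\gamma=\Bigl(1+\frac1d\Bigr)\bigl(d\,\nu\,\zeta(d+1)\bigr)^{1/(d+1)}\cos\frac{\pi}{d+1}.
$$

1) For both signs, $\log\sum_{v\le w}\chi_v^\pm\sim\gamma\,w^{d/(d+1)}$ as
$w\to\infty$.

2) Let $b(w)$ be the dimension of the part of weight at most $w$ in either
$H^*(\g,\g_0)$ or $H^*(\g)$. There is a constant $C$ such that, as $w\to\infty$,
$$
(\gamma-o(1))\,w^{d/(d+1)}\le\log b(w)\le C\,w^{d/(d+1)}.
$$
Both cohomology spaces are nonzero in infinitely many degrees.
\end{Theorem}

For Hamiltonian fields on the plane, $\gamma=\frac34(2\zeta(3))^{1/3}\approx1.005$.

We start from Perchik's generating function \cite{P}. It becomes large when $t$
tends to $1$ along a suitable complex direction. Such directions are also used in
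the asymptotics of supersymmetric indices \cite{CKKN}.

The relative cochains are the $G$-invariants in
$\Lambda(\bigoplus_{j\ne0}\g_j^*)$. Hence, for $0<|t|<1$,
\begin{equation}\label{P}
P(t):=\sum_w\chi_wt^w=\int_GE(t,g)\,e^{\Phi(t,g)}\,dg,\qquad
\Phi(t,g)=-\sum_{m\ge1}\frac{c(t^m,g^m)}m .
\end{equation}
Here $c(t,g)=\sum_{j\ge1}t^j\tr(g|\g_j^*)$, and $E$ is the contribution of the
negative weights. It equals $1$ for $\fh^0,\fs^0$, it equals
$\det(1-t^{-1}g^{-1})$ for $\fh,\fs$, and it equals
$(1-t^{-2})\det(1-t^{-1}g^{-1})$ for $\fp$.

In the Hamiltonian case $\g_j^*=S^{j+2}V$. In the divergence-free case $\g_j^*$
has the character of $S^{j+1}V\otimes V^*-S^jV$. So, up to a Laurent polynomial
in $t$, the series $c(t,g)$ is
$$
\frac{t^{-2}}{\det(1-tg)}\qquad\mbox{or}\qquad\frac{t^{-1}\tr g^{-1}-1}{\det(1-tg)},
$$
respectively. It follows that
\begin{equation}\label{Q}
c(t,g)=\frac{Q(t,g)}{\det(1-tg)},
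\end{equation}
where $Q$ is a polynomial in $t$ and the entries of $g$, divisible by $t$, and
$Q(t,g)=\nu$ whenever $g\in G$ and $tg=1$. For $|t|=e^{-\sigma}$ and $g\in G$ we
get
\begin{equation}\label{dom}
|c(t^m,g^m)|\le C\,e^{-m\sigma}(1-e^{-m\sigma})^{-d}\le C'(m\sigma)^{-d}.
\end{equation}
Put
$$
\alpha=\frac\pi{d+1},\qquad\tau=1+i\tan\alpha,\qquad\kappa=\nu\,\zeta(d+1)\cos^{d+1}\alpha .
$$

\begin{Lemma}
Consider a sequence of pairs $(t,g)$ with $g\in G$, $|t|=e^{-\sigma}$ and
$\sigma\to0$. Then $\limsup\sigma^d\re\Phi(t,g)\le\kappa$. If
$\sigma^d\re\Phi(t,g)\to\kappa$, then along a subsequence either all eigenvalues
of $tg$ are $1-\sigma\tau+o(\sigma)$, or all of them are
$1-\sigma\bar\tau+o(\sigma)$.
\end{Lemma}

{\em Proof.} By (\ref{dom}), the $m$-th term of $\sigma^d\Phi$ is $O(m^{-d-1})$
uniformly, so we can estimate term by term. Fix $m$, and let $u_1,\dots,u_d$ be
the eigenvalues of $tg$. Since $|u_j^m|=e^{-m\sigma}$, along a subsequence
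$$
\frac{m\sigma}{1-u_j^m}\to\cos\alpha_j\,e^{-i\alpha_j},\qquad|\alpha_j|\le\frac\pi2 .
$$
If all these limits are nonzero, then $t^mg^m\to1$ and $Q(t^m,g^m)\to\nu$. If one
of them is zero, the term tends to zero. In both cases the real part of the
$m$-th term of $\sigma^d\Phi$ tends to
$$
\nu\,m^{-d-1}\prod_{j=0}^d\cos\alpha_j,\qquad
\alpha_0\equiv\pi-\alpha_1-\dots-\alpha_d\pmod{2\pi}.
$$
If the product is positive, we can take all $|\alpha_j|<\pi/2$, including $j=0$.
The sum of the $\alpha_j$ is an odd multiple of $\pi$, so $\sum|\alpha_j|\ge\pi$.
The function $\log\cos$ is strictly concave and decreasing on $[0,\pi/2)$. Hence
the product is at most $\cos^{d+1}\alpha$, with equality only if all $\alpha_j$
equal $\alpha$ or all equal $-\alpha$.

Summing over $m$ gives the first claim. If the limit is $\kappa$, then equality
must hold for $m=1$. Since $\cos\alpha\,e^{-i\alpha}=1/\tau$, this is the second
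claim.\qed

\begin{Proposition}
As $\sigma\to0$, the following hold.

1) $\log\max_{|t|=e^{-\sigma}}|P(t)|\le(\kappa+o(1))\sigma^{-d}$.

2) $\log|P(e^{-\sigma})|\le(\kappa-\delta)\sigma^{-d}$ for some $\delta>0$.

3) $\log|P(e^{-\sigma\tau})|=(\kappa+o(1))\sigma^{-d}$.
\end{Proposition}

{\em Proof.} The factor $E$ is bounded for $|t|$ near $1$, so 1) follows from
Lemma 5. In the equality case of that lemma, $t^d=\det(tg)$ is
$1-d\sigma\tau+o(\sigma)$ or $1-d\sigma\bar\tau+o(\sigma)$. This is impossible
for real $t$, which proves 2).

Now let $t=e^{-\sigma\tau}$. Then only the first alternative is possible, and it
gives $g=1+o(\sigma)$. For $X$ in the Lie algebra of $G$ put $|X|^2=-\tr X^2$.
We conclude that, for any fixed $\eta>0$, the integral (\ref{P}) over the
complement of $\{e^{\sigma X}:|X|\le\eta\}$ is
$O(\exp((\kappa-\delta')\sigma^{-d}))$ with some $\delta'>0$.

For the rest of the integral put $\phi_\sigma(X)=\sigma^d\Phi(t,e^{\sigma X})$.
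Let $X$ lie in a small enough fixed ball in the complex Lie algebra $\g_0$. By
(\ref{Q}), the bound (\ref{dom}) still holds for $g=e^{\sigma X}$, with $\sigma/2$
in place of $\sigma$. So the functions $\phi_\sigma$ are holomorphic and
uniformly bounded on this ball, and they converge to
$$
\phi_0(X)=-\frac{\nu\,\zeta(d+1)}{\det(\tau-X)}
=-\nu\,\zeta(d+1)\,\tau^{-d}\Bigl(1+\frac{\tr X^2}{2\tau^2}+\cdots\Bigr).
$$
They are invariant under conjugation, and $\g_0$ is simple. Therefore
$$
\phi_\sigma(X)=\phi_\sigma(0)-a_\sigma|X|^2+O(|X|^3)
$$
uniformly in $\sigma$, by the Cauchy estimates, and $a_\sigma\to a_0$. Using
$\tau=e^{i\alpha}/\cos\alpha$ and $(d+1)\alpha=\pi$, we find
$$
\re\phi_0(0)=\kappa,\qquad
a_0=\tfrac12\,\nu\,\zeta(d+1)\cos^{d+2}\alpha\;e^{-i\alpha}.
$$
In particular $\re a_0>0$. Choose $\eta$ so small that, for small $\sigma$,
$$
\re\bigl(\phi_\sigma(X)-\phi_\sigma(0)\bigr)\le-\tfrac12\re a_0\,|X|^2
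\qquad\mbox{for }|X|\le\eta .
$$

The explicit form of $E$ shows that $\sigma^{-e}E(t,e^{\sigma X})$ converges
uniformly on this ball to a polynomial which is nonzero at $X=0$. Here $e$ is
$0$, $d$ or $d+1$ in the three cases. Write the Haar measure in exponential
coordinates and substitute $X=\sigma^{d/2}Y$. By dominated convergence, our
integral is
$$
\sigma^{e'}\exp\bigl(\sigma^{-d}\phi_\sigma(0)\bigr)\Bigl(C_0\int e^{-a_0|Y|^2}dY+o(1)\Bigr)
$$
with constants $e'$ and $C_0\ne0$. The Gaussian integral is nonzero. This proves
3).\qed

{\em Proof of Theorem 2.} 1) Put $S^\pm(\sigma)=\sum_w\chi_w^\pm e^{-\sigma w}$.
Bound $\chi_w$ by the Cauchy inequality on the circle
$|t|=e^{-(1-\eta)\sigma}$, sum over $w$, and let $\eta\to0$. By part 1) of the
proposition,
$$
\log(S^++S^-)\le(\kappa+o(1))\sigma^{-d}.
$$
Since $S^++S^-\ge|P(e^{-\sigma\tau})|$, part 3) turns this into an equality. By
part 2), the difference $S^+-S^-=P(e^{-\sigma})$ is negligible in comparison. So
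$\log S^\pm\sim\kappa\sigma^{-d}$ for both signs.

We apply the Tauberian theorem of Hardy--Ramanujan and Kohlbecker
\cite[Theorem 4.12.1]{BGT}: if $a_w\ge0$ and
$\log\sum a_we^{-\sigma w}\sim\kappa\sigma^{-d}$ as $\sigma\to0$, then
$$
\log\sum_{v\le w}a_v\sim\Bigl(1+\frac1d\Bigr)(d\kappa)^{1/(d+1)}w^{d/(d+1)}.
$$
The constant on the right is $\gamma$.

2) The lower bound for $H^*(\g,\g_0)$ follows from 1). For $H^*(\g)$ we use
Cartan's model of equivariant cohomology \cite{GS}. The projection $\g\to\g_0$ is
a connection on the cochain algebra, so the $G$-equivariant cohomology of this
algebra is $H^*(\g,\g_0)$. Hence there is a spectral sequence, preserving the
weights, from $\Sym(\g_0^*)^G\otimes H^*(\g)$ to $H^*(\g,\g_0)$. The elements of
$\g_0^*$ have degree $2$ and weight $0$ in it. A relative cochain of weight $w$
has degree at most $w+2d+3$. So in weights up to $w$ the dimension of
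$H^*(\g,\g_0)$ is at most that of $H^*(\g)$ times a polynomial in $w$. This gives
the lower bound for $H^*(\g)$.

For $0<\sigma<1$, the space of all cochains of weight at most $w$ has dimension
at most
$$
Ce^{\sigma w}\prod_{j\ge1}(1+e^{-\sigma j})^{\dim\g_j}\le C\exp\bigl(\sigma w+c(e^{-\sigma},1)\bigr).
$$
Taking $\sigma=w^{-1/(d+1)}$ and using (\ref{dom}), we get the upper bound.
Finally, the cochains of bounded degree and of weight at most $w$ form a space
whose dimension grows polynomially in $w$. So the cohomology cannot be confined
to finitely many degrees.\qed

The algebra of all formal vector fields and the contact algebra contain their
grading elements. Their cohomology therefore lies in weight zero and is
finite-dimensional \cite{Fu}. Thus Theorem 2 decides the finiteness question for
all four of Cartan's series. It does not compute the individual groups. We end
with what the two theorems say about the Poisson bracket itself.

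\begin{Corollary}
Let $\fp$ be the Poisson algebra in $2n$ variables.

1) The cohomology $H^*(\fp;\fp)$, which governs deformations of the Poisson
bracket, is nonzero in infinitely many degrees.

2) The dimension of $H^q(\fp)$ is at least the number of partitions of $q$ into
distinct odd parts greater than $2n$. In particular $H^q(\fp)\ne0$ for every
$q\ge4n+3$.
\end{Corollary}

{\em Proof.} 1) The module $\fp$ is coinduced from the trivial module over the
stabilizer of the origin, which is $\C\oplus\fh^0$. By Shapiro's lemma \cite{Fu},
$H^*(\fp;\fp)=H^*(\C\oplus\fh^0)$, and this contains $H^*(\fh^0)$. Apply
Theorem 2.

2) Filter the Moyal algebra $\fa$ by the degree of polynomials minus two. The
associated graded Lie algebra is the polynomial Poisson algebra. The induced
filtration of $C(\fa)$ is exhaustive, and bounded below in each degree, so its
spectral sequence converges. In each weight the homology of the polynomial
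Poisson algebra is dual to the cohomology of $\fp$. Hence
\begin{equation}\label{semi}
\dim H_q(\fa)\le\dim H^q(\fp).
\end{equation}
The left side is given by Corollary 2.\qed

\begin{thebibliography}{BFFLS}

\bibitem[AR]{AR} S. Amitsur, A. Regev, PI-algebras and their cocharacters,
J. Algebra 78 (1982).

\bibitem[BCM]{BCM} M. Bre\v sar, M. Chebotar, W. Martindale,
{\em Functional Identities}, Birkh\"auser, 2007.

\bibitem[BFFLS]{BFFLS} F. Bayen, M. Flato, C. Fronsdal, A. Lichnerowicz,
D. Sternheimer, Deformation theory and quantization I, Ann. Physics 111 (1978).

\bibitem[BGT]{BGT} N. Bingham, C. Goldie, J. Teugels, {\em Regular Variation},
Cambridge Univ. Press, 1987.

\bibitem[BR]{BR} A. Berele, A. Regev, Hook Young diagrams with applications to
combinatorics and to representations of Lie superalgebras, Adv. Math. 64 (1987).

\bibitem[CKKN]{CKKN} S. Choi, J. Kim, S. Kim, J. Nahmgoong, Large AdS black holes
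from QFT, arXiv:1810.12067.

\bibitem[Fe]{Fe} B. Feigin, The Lie algebras $\gl(\lambda)$ and cohomologies of
Lie algebras of differential operators, Russian Math. Surveys 43:2 (1988).

\bibitem[Fr]{Fr} B. Fresse, {\em Modules over Operads and Functors},
Lecture Notes in Math. 1967, Springer, 2009.

\bibitem[FT]{FT} B. Feigin, B. Tsygan, Cohomologies of Lie algebras of
generalized Jacobi matrices, Funct. Anal. Appl. 17 (1983).

\bibitem[Fu]{Fu} D. Fuks, {\em Cohomology of Infinite-Dimensional Lie Algebras},
Consultants Bureau, 1986.

\bibitem[GKF]{GKF} I. Gelfand, D. Kalinin, D. Fuks, Cohomology of the Lie algebra
of Hamiltonian formal vector fields, Funct. Anal. Appl. 6 (1972).

\bibitem[GS]{GS} V. Guillemin, S. Sternberg, {\em Supersymmetry and Equivariant
de Rham Theory}, Springer, 1999, Chapters 5 and 6.

\bibitem[Gu]{Gu} S. Gutt, Second et troisi\`eme espaces de cohomologie
diff\'erentiable de l'alg\`ebre de Lie de Poisson d'une vari\'et\'e symplectique,
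Ann. Inst. H. Poincar\'e A 33 (1980).

\bibitem[K]{K} M. Kontsevich, Deformation quantization of Poisson manifolds,
Lett. Math. Phys. 66 (2003).

\bibitem[KM]{KM} D. Kotschick, S. Morita, The Gel'fand--Kalinin--Fuks class and
characteristic classes of transversely symplectic foliations, arXiv:0910.3414.

\bibitem[La]{La} A. Lascoux, Syzygies des vari\'et\'es d\'eterminantales,
Adv. Math. 30 (1978).

\bibitem[Le]{Le} J. H. Lee, Trace relations and open string vacua,
arXiv:2312.00242.

\bibitem[LQ]{LQ} J.-L. Loday, D. Quillen, Cyclic homology and the Lie algebra
homology of matrices, Comment. Math. Helv. 59 (1984).

\bibitem[MSS]{MSS} S. Morita, T. Sakasai, M. Suzuki, Computations in formal
symplectic geometry and characteristic classes of moduli spaces,
Quantum Topol. 6 (2015).

\bibitem[Mu]{Mu} S. Murthy, Unitary matrix models, free fermion ensembles, and
the giant graviton expansion, arXiv:2202.06897.

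\bibitem[P]{P} J. Perchik, Cohomology of Hamiltonian and related formal vector
field Lie algebras, Topology 15 (1976).

\bibitem[R]{R} L. Rowen, {\em Polynomial Identities in Ring Theory},
Academic Press, 1980, Chapter 1.

\bibitem[Sh1]{Sh1} B. Shoikhet, Cohomology of the Lie algebras of differential
operators: lifting formulas, Amer. Math. Soc. Transl. (2) 185 (1998).

\bibitem[Sh2]{Sh2} B. Shoikhet, Lifting formulas, Moyal product, and Feigin
spectral sequence, arXiv preprint, 1998.

\bibitem[Sr]{Sr} R. Sridharan, Filtered algebras and representations of Lie
algebras, Trans. Amer. Math. Soc. 100 (1961).

\bibitem[SSW]{SSW} S. Sam, A. Snowden, J. Weyman, Homology of Littlewood
complexes, Selecta Math. 19 (2013).

\bibitem[T]{T} D. Tamarkin, Quantization of Poisson structures on $\R^2$,
arXiv preprint, May 1997.

\bibitem[Ts]{Ts} B. Tsygan, The homology of matrix Lie algebras over rings and
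the Hochschild homology, Russian Math. Surveys 38:2 (1983).

\bibitem[V]{V} J. Vey, D\'eformation du crochet de Poisson sur une vari\'et\'e
symplectique, Comment. Math. Helv. 50 (1975).

\bibitem[W]{W} J. Weyman, {\em Cohomology of Vector Bundles and Syzygies},
Cambridge Univ. Press, 2003.

\end{thebibliography}
\end{document}
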